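# Full regularity for the steady Hall-MHD system in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $H^1$ weak solution of the three-dimensional steady Hall magnetohydrodynamics system with smooth forces is smooth. No smallness, symmetry or local energy inequality is assumed. The singular set in the partial regularity theorem of Chae and Wolf is shown to be empty under their own hypothesis on the force, and that hypothesis is sharp. Regularity holds up to the boundary, both for a perfectly conducting wall and for a normal magnetic field. As consequences we obtain smooth steady states for arbitrarily large forces, and smooth forward self-similar solutions of resistive electron MHD for arbitrarily large scale-invariant data.

## 1. Introduction

The steady Hall-MHD system in an open set $\Omega\subset\mathbb R^3$ is

$$-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=J\times B+f,\qquad \operatorname{div}u=0, \tag{1.1}$$

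$$\operatorname{curl}E=0,\qquad \operatorname{div}B=0,\qquad\text{where } J=\operatorname{curl}B,\quad E=J+(J-u)\times B-g. \tag{1.2}$$

Here $\nu>0$, and the resistivity and the Hall coefficient have been scaled to $1$. The first equation in (1.2) is the induction equation
$$-\Delta B+\operatorname{curl}(J\times B)-\operatorname{curl}(u\times B)=\operatorname{curl}g.$$
A *weak solution* is a pair $u,B\in H^1_{\rm loc}(\Omega)$ satisfying (1.1)–(1.2) in distributions. In a bounded domain we also consider solutions in $H^1(\Omega)$ with $u=0$ on $\partial\Omega$ and one of the conditions

$$\text{(P)}\quad B\cdot n=0,\ \ E\times n=0;\qquad\qquad \text{(N)}\quad B\times n=0 .$$

Condition (P) is the nonlinear perfectly conducting wall condition [1]. Its second part means that $\int_\Omega E\cdot\operatorname{curl}\psi=0$ for all $\psi\in C_c^\infty(\mathbb R^3)$. Condition (N) is the one used in [17, 18].

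The Hall term $\operatorname{curl}(J\times B)$ makes (1.2) a quasilinear system. Its scaling is $B(x)\mapsto B(rx)$, so the energy space $H^1$ is supercritical by half a derivative.

### Previous results

- Chae and Wolf [6] considered *suitable* weak solutions, which satisfy a local energy inequality. For $g$ in a Morrey space $M^{2,\lambda}$ with $\lambda>1$, they proved that $B$ is Hölder continuous outside a closed set $\Sigma(B)$ of Hausdorff dimension at most one. They left open even whether $\mathcal H^1(\Sigma(B))<\infty$.
- Chae and Wolf [7] proved full regularity for solutions that depend on only two variables.
- Under (N), Zeng [17] constructed weak solutions for general forces and $H^2$ solutions for small forces.
- Under (N), Zeng and Zhang [18] proved Hölder continuity for $g\in L^q$, $q>3$, *assuming* $B\in L^\infty$. They constructed such solutions for small forces.
- For well-posedness with small forces in critical spaces, see Ferreira and da Silva [9] and their references.

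To my knowledge, both the regularity of general three-dimensional weak solutions and the existence of a regular solution for general large forces were open.

### Results

**Theorem 1.** If $f,g\in C^\infty(\Omega)$, every weak solution of (1.1)–(1.2) is smooth in $\Omega$. If $\Omega$ is bounded and smooth and $f,g\in C^\infty(\overline\Omega)$, every $H^1(\Omega)$ weak solution satisfying $u|_{\partial\Omega}=0$ and (P) or (N) belongs to $C^\infty(\overline\Omega)$.

This follows from an estimate for (1.2) alone. Write $D_r(x)$ for balls and $D_r=D_r(0)$. The space $M^{2,\lambda}(U)$ consists of the functions $h$, extended by zero outside $U$, for which
$$[h]_\lambda^2=\sup_{x\in\mathbb R^3,\ r>0}r^{-\lambda}\int_{D_r(x)}|h|^2<\infty .$$
By Hölder's inequality, $L^q\subset M^{2,3-6/q}$ for $q\ge2$.

**Theorem 2.** Let $\Omega$ be bounded, $1<\lambda<3$ and $\alpha=(\lambda-1)/2$. Let $u,g\in M^{2,\lambda}(\Omega)$ with $\operatorname{div}u=0$, and let $B\in H^1(\Omega)$ solve (1.2). Then for every open $\Omega'\Subset\Omega$,
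$$\|B\|_{C^{\alpha}(\overline{\Omega'})}+\|\nabla B\|_{M^{2,\lambda}(\Omega')}\le C .$$
The constant depends only on $\lambda,\Omega,\Omega'$ and an upper bound for $\|B\|_{H^1}+[u]_\lambda+[g]_\lambda$. One may take $\Omega'=\Omega$ if $\partial\Omega$ is $C^2$, $u\cdot n=0$, and (P) or (N) holds.

Since $H^1\subset L^6\subset M^{2,2}$, the set $\Sigma(B)$ of [6, Theorem 5.3] is empty, and suitability is unnecessary. On $C^2$ domains the assumption $B\in L^\infty$ of [18] holds automatically.

The restriction $\lambda>1$ is sharp. In $D_{1/3}$ take
$$u=0,\qquad B=\operatorname{curl}\big(x_1\log\log(1/|x|)\,e_3\big),\qquad f=-J\times B,\qquad g=J+J\times B.$$
Then $|\nabla B|\le C/(|x|\log(1/|x|))$. This is a weak solution with $f,g\in L^3\subset M^{2,1}$ and with $B$ unbounded.

**Corollary 3 (large smooth steady states).** Let $\Omega$ be a smooth bounded domain of any topology, and let $f,g\in C^\infty(\overline\Omega)$. For each of (P) and (N), the boundary value problem has a solution in $C^\infty(\overline\Omega)$. On $\mathbb R^3$, for all smooth $f\in L^{6/5}$ and $g\in L^2$, there is a smooth solution with $u,B\in \dot H^1\cap L^6$.

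The next consequence is an analogue of the Jia–Šverák theorem for the Navier–Stokes equations [12].

**Corollary 4 (large self-similar solutions).** Let $B_0\in C^\infty(\mathbb R^3\setminus\{0\})$ be divergence free and homogeneous of degree $0$. The electron MHD equations
$$\partial_tB+\operatorname{curl}(\operatorname{curl}B\times B)=\Delta B,\qquad \operatorname{div}B=0$$
have a solution $B(x,t)=\mathcal B(x/\sqrt t)$ that is smooth on $\mathbb R^3\times(0,\infty)$ and satisfies $\|B(t)-B_0\|_{L^2}\le Ct^{3/4}$.

We make no claim about the general time-dependent problem.

### The method

Put $V=J-u$ and $F=g-u$. Locally $E=\nabla\phi$, so
$$V+V\times B=\nabla\phi+F,\qquad \operatorname{div}V=0. \tag{1.3}$$
Solving for $V$ gives
$$V=\mathcal A(B)(\nabla\phi+F),\qquad \mathcal A(B)\xi=\frac{\xi+B\times\xi+(B\cdot\xi)B}{1+|B|^2}. \tag{1.4}$$
Thus $\phi$ solves a scalar equation, as observed in [18]. This equation is uniformly elliptic only when $B$ is bounded. We overcome the degeneracy in three steps.

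1. Since $B\in H^1$, the set where the equation degenerates has zero capacity. Hence every weak solution satisfies the energy identities for truncations of $\phi$.
2. The potential $\phi$ is bounded. This bound is scale invariant and gives $B\in BMO$. The role of $\phi$ resembles that of the head pressure in the work of Frehse and Růžička [10].
3. We move a ball along the mean magnetic field and treat the parameter of the motion as a fourth variable. In four variables the ellipticity is controlled by the *oscillation* of $B$ instead of its size. De Giorgi's method [8] then gives a Dini modulus of continuity for $\phi$, which makes $B$ continuous.

Step 3 is inspired by the moving frames of Caffarelli and Vasseur [5] and by the lifting idea of Rothschild and Stein [14].

## 2. Local form of the problem

Sections 2–5 prove Theorem 2. Constants $C$ have the dependence stated there. Suprema and oscillations are essential ones. We write
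$$\langle\xi\rangle=(1+|\xi|^2)^{1/2},\qquad \ell(r)=\log(2+1/r),\qquad e_h(x,r)=\frac1r\int_{D_r(x)}|h|^2 .$$

We use **Adams' trace inequality** [2, Theorem 7.2.2]. Let $\mu$ be an absolutely continuous measure on $\mathbb R^N$ that gives mass at most $Kr^\tau$ to every ball of radius $r$. If $1<p<N$ and $q=\tau p/(N-p)>p$, then on a bounded Lipschitz domain $U$,
$$\|w\|_{L^q(U,\mu)}\le C(K,\tau,p,U)\,\|w\|_{W^{1,p}(U)}. \tag{2.1}$$
Our domains $U$ will be balls and cylinders of radius between $1/2$ and $3$, for which the constant is uniform. Since $\lambda>1$, we can fix $p\in(3/2,2)$ with
$$q_3:=\frac{\lambda p}{3-p}>2,\qquad q_4:=\frac{(\lambda+1)p}{4-p}>2 .$$

We also use the usual iteration lemma: if $0\le y_{j+1}\le C^{j+1}y_j^{1+\delta}$ with $\delta>0$, and $y_0$ is small in terms of $C$ and $\delta$, then $y_j\to0$.

### Localization and reflection

By compactness it suffices to prove the estimate near one point $x_0$. Replace $B,u,g$ by $B(x_0+r_0x)$, $r_0u(x_0+r_0x)$, $r_0g(x_0+r_0x)$. This preserves (1.2). Let $G$ be the rescaled domain.

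At an interior point, choose $r_0$ so that $D_8\subset G$, and put $s\equiv1$ and $d_-\equiv0$.

At a boundary point, let $d$ be the signed distance to $\partial G$, positive in $G$, and let $d_-=\max(-d,0)$. Let $\kappa=\kappa(\lambda)$ be a small constant, to be fixed in Lemma 7. Choose $r_0$ so that $D_8$ lies in one boundary coordinate patch, and so that $d$ is $C^2$ with $|\nabla^2d|\le\kappa$ on $\{|d|<8\}$. Put
$$R(x)=x-2d\,\nabla d,\qquad S=I-2\nabla d\otimes\nabla d .$$
The map $R$ is a $C^1$ involution exchanging the two sides of $\partial G$, and $\nabla d\circ R=\nabla d$. The matrix $S$ is orthogonal, $\det S=-1$, and $\nabla R=S+O(\kappa|d|)$. In particular $R$ is $2$-Lipschitz on $D_8$ and fixes $0$.

Let $s_0=-1$ in case (P) and $s_0=1$ in case (N). Put $s=1$ in $G$ and $s=s_0$ outside $G$.

**Lemma 5.** A potential $\phi$ of $E$, the fields $V$ and $B$, and the function $\Gamma=|u|+|g|$ extend from $G\cap D_4$ to $D_4$ so that
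$$\|\phi\|_{W^{1,3/2}}+\|V\|_{L^2}+\|B\|_{H^1}+[\Gamma]_\lambda\le C,\qquad \operatorname{div}V=0\ \text{ in }D_4,$$
and, almost everywhere in $D_4$,
$$C^{-1}|V|^2-C\Gamma^2\le V\cdot\nabla\phi\le C(|V|^2+\Gamma^2), \tag{2.2}$$
$$|\nabla\phi-V-s\,V\times B|\le C\Gamma+Cd_-\langle B\rangle|V|, \tag{2.3}$$
$$|\operatorname{curl}B|+|\operatorname{div}B|\le C_0\kappa|\nabla B|+C(|V|+\Gamma+|B|). \tag{2.4}$$
Here $C_0$ is an absolute constant. In case (P), $\phi$ has zero trace on $\partial G$, and both $\phi$ and $B\cdot\nabla d$ are odd under $R$.

*Proof.* We have $E\in L^{3/2}$ because $B\in L^6$. So $E=\nabla\phi$ in a simply connected Lipschitz patch containing $G\cap D_8$. In case (P) the zero extension of $E$ is curl free, so $\phi$ has constant trace on the boundary portion of the patch. We normalize this constant to be $0$. In the other cases we give $\phi$ mean zero. Poincaré's inequality bounds $\phi$ in $W^{1,3/2}$. Inside $G$, (2.2)–(2.4) follow from (1.3) and $J=V+u$.

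Write $h^*=h\circ R$, and define on $D_4\setminus G$
$$\phi=s_0\phi^*,\qquad V=s_0|\det\nabla R|\,(\nabla R)^{-1}V^*,\qquad B=-s_0SB^*,\qquad \Gamma=\Gamma^* .$$
The traces of $\phi$ and $B$ from the two sides agree, which gives the norm bounds. The parity statements are immediate.

For $\eta\in C_c^\infty(D_4)$, a change of variables gives
$$\int V\cdot\nabla\eta=\int_GV\cdot\nabla(\eta+s_0\eta^*).$$
In case (P) this vanishes because $\eta-\eta^*=0$ on $\partial G$. In case (N) it vanishes because $B\times n=0$ implies $J\cdot n=0$, and so $V\cdot n=0$.

Outside $G$ we have $V\cdot\nabla\phi=|\det\nabla R|\,(V\cdot\nabla\phi)^*$, which gives (2.2). Inequality (2.3) follows from (1.3), from $\nabla R=S+O(|d|)$, and from $S\xi\times S\xi'=-S(\xi\times\xi')$. Finally,
$$\nabla B=-s_0S(\nabla B)^*S+O\big(\kappa|(\nabla B)^*|+|B|\big).$$
Conjugation by $S$ preserves the norm, the trace, and the norm of the antisymmetric part. This gives (2.4) for small $\kappa$. ∎

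In particular,
$$|\nabla\phi|\le C(\langle B\rangle|V|+\Gamma). \tag{2.5}$$

### Energy identities for every weak solution

We know only that $\nabla\phi\in L^{3/2}$ and $V\in L^2$, so the next identity needs proof.

**Lemma 6.** Let $T:\mathbb R\to\mathbb R$ be continuous and piecewise affine with finitely many pieces. Let $\zeta$ be Lipschitz with compact support in $D_4$. Then
$$\int\zeta\,T'(\phi)\,V\cdot\nabla\phi=-\int T(\phi)\,V\cdot\nabla\zeta .$$

*Proof.* Suppose first that $T$ is bounded. Put $\chi_N=\min\{1,(2-|B|/N)_+\}$. By (2.5), $\chi_N\nabla\phi\in L^2$. Hence $\zeta T(\phi)\chi_N\in H^1_0(D_4)$, and its gradient is orthogonal to $V$.

The term containing $\nabla\chi_N$ is at most $N^{-1}\|\zeta T(\phi)\|_\infty\|V\|_2\|\nabla B\|_2$, which tends to $0$ as $N\to\infty$. The other terms converge by dominated convergence, because $V\cdot\nabla\phi\in L^1$ by (2.2).

For unbounded $T$, truncate $T$ and use $\phi\in L^2$. ∎

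Let $k\ge0$ and $c\in\mathbb R$. Apply Lemma 6 with $\zeta^2$, first with $T(t)=\operatorname{sgn}(t)(|t|-k)_+$ and then with $T(t)=\max\{-k,\min\{t-c,k\}\}$. By (2.2) and Young's inequality,
$$\int_{\{|\phi|>k\}}\zeta^2|V|^2\le C\int(|\phi|-k)_+^2|\nabla\zeta|^2+C\int_{\{|\phi|>k\}}\zeta^2\Gamma^2, \tag{2.6}$$
$$\int\zeta^2|V|^2\le Ck^2\int|\nabla\zeta|^2+C\int\zeta^2\Gamma^2+C\int_{\{|\phi-c|>k\}}\zeta^2|V|^2. \tag{2.7}$$

### From the current to the field

**Lemma 7.** Let $a=(\lambda+3)/2$. Let $\zeta\ge0$ be Lipschitz with compact support in $D_4$, and put
$$h_\zeta=\zeta(|V|+\Gamma)+(\zeta+|\nabla\zeta|)|B|.$$
If $\kappa(\lambda)$ is small enough, then for all $x\in\mathbb R^3$ and $r>0$,
$$e_{\nabla(\zeta B)}(x,r)\le C\sum_{i\ge0}2^{-(a-1)i}\,e_{h_\zeta}(x,2^ir).$$

*Proof.* Let $Z=\zeta B$. Then $\nabla Z$ is obtained from $(\operatorname{curl}Z,\operatorname{div}Z)$ by products of Riesz transforms. Since $a<3$, the weight $(1+|\cdot-x|/r)^{-a}$ belongs to $A_2$, uniformly in $x$ and $r$. Riesz transforms are therefore uniformly bounded on the corresponding weighted $L^2$ spaces [15, Ch. V].

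By (2.4), $|\operatorname{curl}Z|+|\operatorname{div}Z|\le C_0\kappa|\nabla Z|+Ch_\zeta$. For small $\kappa$ the first term can be absorbed, so $\|\nabla Z\|\le C\|h_\zeta\|$ in the weighted norm. Decomposing into dyadic annuli gives the claim. ∎

## 3. The potential is bounded

**Lemma 8.** Let $P,W\in L^2(\mathbb R^3)$ and $K>0$. Suppose that for all $x$ and $r$,
$$e_P(x,r)\le C\Big(K^2+\sup_{\varrho\ge r}e_W(x,\varrho)\Big).$$
Then there is an open set $O$ such that $[P\mathbf 1_{O^c}]_1\le CK$ and $\|P\mathbf 1_O\|_2\le C\|W\|_2$.

*Proof.* Call a radius $r$ *bad* at $x$ if $e_W(x,r)>K^2$. Let $O$ be the set of points that have a bad radius. If $D_r(x)$ contains a point $x'\notin O$, then $\int_{D_r(x)}P^2\le 2r\,e_P(x',2r)\le CK^2r$. This proves the first bound.

Bad radii are at most $\|W\|_2^2/K^2$. For each $x\in O$, choose a bad radius larger than half the supremum of the bad radii at $x$. By Vitali's lemma there are disjoint chosen balls $D_{r_i}(x_i)$ whose fivefold enlargements cover $O$. No radius $\varrho\ge5r_i$ is bad at $x_i$. Therefore
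$$\int_OP^2\le C\sum_iK^2r_i\le C\sum_i\int_{D_{r_i}(x_i)}W^2\le C\|W\|_2^2.\qquad ∎$$

**Proposition 9.** $\|\phi\|_{L^\infty(D_2)}\le C$.

*Proof.* Let $k_0\ge1$ be a constant to be chosen. Put
$$k_j=k_0(2-2^{-j}),\qquad r_j=2+2^{-j},\qquad A_j=D_{r_j}\cap\{|\phi|>k_j\},$$
$$Y_j=\int_{A_j}\big(|V|^2+\Gamma^2+(|\phi|-k_j)^2\big).$$
Then $Y_j\le C$, independently of $k_0$. By (2.6),
$$Y_{j+2}\le C4^j\int_{A_{j+1}}\big((|\phi|-k_{j+1})^2+\Gamma^2\big). \tag{3.1}$$

*Step 1: the first term of (3.1).* By (2.5) and $B\in L^6$, the function $(|\phi|-k_j)_+$ has norm at most $CY_j^{1/2}$ in $W^{1,3/2}(D_{r_j})$. This space embeds in $L^3$. Hence
$$\int_{A_{j+1}}(|\phi|-k_{j+1})^2\le\frac1{k_{j+1}-k_j}\int_{A_j}(|\phi|-k_j)^3\le C2^jk_0^{-1}Y_j^{3/2}. \tag{3.2}$$

*Step 2: splitting $B$.* Take a cutoff $0\le\zeta\le1$ supported in $D_{r_j}$, equal to $1$ on $D_{r_{j+1}}$, with $|\nabla\zeta|\le C2^j$. Put
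$$P=|\nabla(\zeta B)|,\qquad W=|V|\mathbf 1_{A_j},\qquad K=2^jk_0.$$
Let $\eta$ be a standard cutoff between $D_r(x)$ and $D_{2r}(x)$. Then $\int|\nabla(\zeta\eta)|^2\le C4^jr$. Apply (2.7) with the cutoff $\zeta\eta$, $c=0$ and $k=k_j$. Since $\Gamma$ and $B$ are bounded in $M^{2,1}(D_4)$, we get
$$e_{h_\zeta}(x,r)\le CK^2+Ce_W(x,2r)\qquad\text{for all }x,r.$$
Lemmas 7 and 8 now give $P=P_1+P_2$, with $P_i\ge0$ supported in $D_3$ and
$$[P_1]_1\le C2^jk_0,\qquad \|P_1\|_2\le C2^j,\qquad \|P_2\|_2\le CY_j^{1/2}.$$

Let $H_i=(4\pi|x|^2)^{-1}*P_i$. Then $|B|\le H_1+H_2$ on $D_{r_{j+1}}$, and
$$\|H_2\|_{H^1(D_3)}\le CY_j^{1/2}.$$
Put $\delta=2/p-1\in(0,1/3)$, and let $\mathsf M$ be the Hardy–Littlewood maximal operator. Summing over dyadic annuli, we have on $D_3$
$$H_1\le C\sum_{i\ge-3}\min\{[P_1]_1,\ 2^{-i}\mathsf MP_1\}\le C[P_1]_1^{1-\delta}(\mathsf MP_1)^\delta .$$
The maximal theorem gives
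$$\|H_1\|_{L^{2/\delta}(D_3)}\le C2^jk_0^{1-\delta}.$$

*Step 3: the second term of (3.1).* On $D_{r_{j+1}}$ define
$$w=\max\left\{\min\Big\{1,\frac{(|\phi|-k_j)_+}{k_{j+1}-k_j}\Big\},\ k_0^{-1/2}H_2\right\}.$$
Then $w\ge1$ on $A_{j+1}$. Where the first entry attains the maximum, we have $H_2\le k_0^{1/2}$. So (2.5) gives
$$|\nabla w|\le k_0^{-1/2}|\nabla H_2|+C2^jk_0^{-1}\big((k_0^{1/2}+H_1)|V|+\Gamma\big)\mathbf 1_{A_j}.$$
Since $1/p=1/2+\delta/2$, Hölder's inequality yields
$$\|w\|_{W^{1,p}(D_{r_{j+1}})}\le C4^jk_0^{-\delta}Y_j^{1/2}.$$
By (2.1) with $\mu=\Gamma^2dx$,
$$\int_{A_{j+1}}\Gamma^2\le\big(C4^jk_0^{-\delta}Y_j^{1/2}\big)^{q_3}. \tag{3.3}$$

*Step 4: iteration.* Let $\delta'=\min\{1/2,\ q_3/2-1\}>0$. From (3.1)–(3.3) and $Y_j\le C$,
$$Y_{j+2}\le C^{j+1}k_0^{-\delta}Y_j^{1+\delta'}.$$
Apply the iteration lemma to $y_j=k_0^{-\delta/\delta'}Y_{2j}$. For a sufficiently large $k_0$, depending only on the data, we get $Y_{2j}\to0$. Thus $|\phi|\le2k_0$ on $D_2$. ∎

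Now fix a cutoff $\zeta$ supported in $D_2$ and equal to $1$ on $D_1$, and put $Z=\zeta B$. Applying (2.7) as in Step 2, with $k=\|\phi\|_{L^\infty(D_2)}$, gives $[h_\zeta]_1\le C$. Lemma 7 then gives $[\nabla Z]_1\le C$.

Let $Z_\rho(x)$ be the mean of $Z$ over $D_\rho(x)$. This is a $C^1$ function of $x$. By the Poincaré and John–Nirenberg inequalities, for $0<\rho\le1$ and $1\le q<\infty$,
$$|\nabla Z_\rho|\le \frac C\rho,\qquad |Z_\rho|\le C\ell(\rho),\qquad \rho^{-3}\int_{D_{5\rho}(x)}|Z-Z_\rho(x)|^q\le C_q. \tag{3.4}$$

## 4. Decay of the oscillation

Let $Q_r=D_r\times(-r,r)\subset\mathbb R^4$, and fix $p_1\in(p,2)$. We first prove a form of De Giorgi's lemma.

**Lemma 10.** For every $K\ge1$ there is $\theta=\theta(K,\lambda,p,p_1)\in(0,1)$ with the following property. Let $\mu$ be an absolutely continuous measure on $Q_1$, with density at least $1$, that gives mass at most $Kr^{\lambda+1}$ to every ball of radius $r$. Let $U\in W^{1,p_1}_{\rm loc}(Q_1)$ satisfy
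$$U\le1,\qquad |Q_{3/4}\cap\{U\le0\}|\ge1/K.$$
Suppose that for some $\varepsilon\in[0,\theta]$, all $0\le k<1$ and all $\frac12\le r<r'<1$,
$$\|\nabla(U-k)_+\|_{L^{p_1}(Q_r)}\le K\,\frac{1-k+\varepsilon}{r'-r}\,\mu\big(Q_{r'}\cap\{U>k\}\big)^{1/2}. \tag{4.1}$$
Then $U\le1-\theta$ on $Q_{1/2}$.

*Proof.* We take $\theta=2^{-N-1}$ with $N$ large. The constants below are independent of $N$.

For $0\le i\le N$ let $k_i=1-2^{-i}$. For $i<N$ put $w_i=\min\{1,2^{i+1}(U-k_i)_+\}$. By (4.1), $\|\nabla w_i\|_{L^{p_1}(Q_{3/4})}\le C$. The sets $\{k_i<U<k_{i+1}\}$ are disjoint, so one of them has measure at most $C/N$. For that $i$, Hölder's inequality gives
$$\|\nabla w_i\|_{L^p(Q_{3/4})}\le CN^{-(1/p-1/p_1)}.$$
The function $w_i$ vanishes on a subset of $Q_{3/4}$ of measure at least $1/K$, and it equals $1$ where $U>k_N$. By Poincaré's inequality and (2.1),
$$\mu\big(Q_{3/4}\cap\{U>1-2\theta\}\big)\le CN^{-q_4(1/p-1/p_1)}. \tag{4.2}$$

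Next put
$$l_j=1-\theta-2^{-j}\theta,\qquad r_j=\tfrac12+2^{-j-2},\qquad y_j=\mu(Q_{r_j}\cap\{U>l_j\}).$$
By (2.1), (4.1) and the lower bound on the density of $\mu$,
$$2^{-j-1}\theta\,y_{j+1}^{1/q_4}\le C\|(U-l_j)_+\|_{W^{1,p}(Q_{r_{j+1}})}\le C2^j\theta\,y_j^{1/2}.$$
Hence $y_{j+1}\le C^{j+1}y_j^{q_4/2}$, with $q_4>2$. For large $N$, (4.2) makes $y_0$ small enough that $y_j\to0$. ∎

The next proposition is the central step. The factor $1-\theta$ does not deteriorate when the mean of $B$ is large.

**Proposition 11.** There are $C_1\ge1$ and $\rho_0,\theta\in(0,1)$, depending only on the data, with the following property. Let $z\in D_{1/2}$, $0<\rho\le\rho_0$ and $\hat\rho=C_1\ell(\rho)\rho$. If $z\in\partial G$ or $D_{\hat\rho}(z)\subset G$, then
$$\operatorname*{osc}_{D_{\rho/2}(z)}\phi\le(1-\theta)\operatorname*{osc}_{D_{\hat\rho}(z)}\phi+C\ell(\rho)\rho^\alpha .$$

*Proof.* **Step 1: lifting.** For $|t|\le1$ solve
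$$\gamma'(t)=\rho\Lambda(t),\qquad \Lambda(t)=Z_\rho(\gamma(t)),\qquad \gamma(0)=z .$$
By (3.4), $|\Lambda'|\le C|\Lambda|$. With $L=\langle\Lambda(0)\rangle$, Gronwall's inequality and (3.4) give
$$C^{-1}L\le\langle\Lambda(t)\rangle\le CL,\qquad 1\le L\le C\ell(\rho).$$
Choose $C_1$, and then $\rho_0$, so that $D_{5\rho}(\gamma(t))\subset D_{\hat\rho}(z)\subset D_1$ for $|t|\le1$.

For $(y,t)\in Q_1$ let $X(y,t)=\gamma(t)+\rho y$, and define
$$\Phi=\phi\circ X,\qquad \tilde B=B\circ X,\qquad \tilde V=\rho\,V\circ X,\qquad \tilde\Gamma=\rho\,\Gamma\circ X,$$
$$b=\tilde B-\Lambda(t),\qquad m=1+|b|,\qquad \mathcal E=\tilde V+s\,\tilde V\times\tilde B .$$
Here we write $s$ for $s\circ X$. By (3.4), $\|m\|_{L^q(Q_1)}\le C_q$ for every $q<\infty$. Also
$$\frac{L}{Cm}\le\langle\tilde B\rangle\le CLm,\qquad |\mathcal E|\le\langle\tilde B\rangle|\tilde V| . \tag{4.3}$$
Since $d_-\circ X\le\hat\rho$ and $\hat\rho L\le C$, inequality (2.3) becomes
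$$|\nabla_y\Phi-\mathcal E|\le C(m|\tilde V|+\tilde\Gamma). \tag{4.4}$$

We have $\partial_t\Phi=\Lambda\cdot\nabla_y\Phi$. Moreover $\Lambda\cdot\mathcal E=\Lambda\cdot(\tilde V+s\tilde V\times b)$, because $\Lambda\cdot(\tilde V\times\Lambda)=0$. So all four derivatives obey the same bound:
$$|\nabla_{y,t}\Phi|\le CL\,(m|\tilde V|+\tilde\Gamma). \tag{4.5}$$

**Step 2: a reference level.** We choose $c\in\mathbb R$ so that, for both signs,
$$|Q_{3/4}\cap\{\pm(\Phi-c)\le0\}|\ge1/C. \tag{4.6}$$
Except when $z\in\partial G$ in case (P), we have $s=1$ on $Q_1$, and we take $c$ to be a median of $\Phi$ on $Q_{3/4}$.

If $z\in\partial G$ in case (P), we take $c=0$ and check (4.6) as follows. Suppose $|d(\gamma(t))|\le\rho$. For $x\in D_\rho(\gamma(t))$ we have $Rx\in D_{5\rho}(\gamma(t))$. Since $B\cdot\nabla d$ is odd,
$$2\Lambda\cdot\nabla d(x)=\big((\Lambda-B(x))+(\Lambda-B(Rx))\big)\cdot\nabla d(x).$$
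Average over $x$, and use (3.4) together with $|\Lambda|\,|\nabla d(x)-\nabla d(\gamma(t))|\le CL\rho\le C$. This gives $|\Lambda\cdot\nabla d(\gamma(t))|\le C$, that is, $|(d\circ\gamma)'|\le C\rho$.

By continuity, $|d(\gamma(t))|\le\rho/16$ for $|t|\le1/C$. For these $t$, the map $R$ sends $D_{\rho/8}(\gamma(t))$ into $D_{\rho/2}(\gamma(t))$. Since $\phi$ is odd, (4.6) follows.

**Step 3: an energy inequality uniform in $L$.** Let $w=(\pm(\Phi-c)-k)_+$ with $k\ge0$, and let $\eta\in C_c^\infty(Q_1)$. Apply Lemma 6 for each $t$, integrate in $t$, and use (2.2):
$$\int_{\{w>0\}}\eta^2|\tilde V|^2\le C\Big|\int w\,\tilde V\cdot\nabla_y\eta^2\Big|+C\int_{\{w>0\}}\eta^2\tilde\Gamma^2. \tag{4.7}$$
To compensate for the factor $L$ in (4.5), we must gain a factor $L^{-1}$ in the first term on the right.

Put $\beta(\xi)=\xi/\langle\xi\rangle^2$. The distance formula for inversion in $\mathbb R^4$, applied to the points $(\xi,1)$ and $(\xi',1)$, gives
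$$|\beta(\xi)-\beta(\xi')|\le\frac{|\xi-\xi'|}{\langle\xi\rangle\langle\xi'\rangle}. \tag{4.8}$$
Let $\sigma=\beta(\tilde B)\cdot\tilde V$. Since $\tilde V=\mathcal A(s\tilde B)\mathcal E$ and $\tilde B\cdot\mathcal E=\tilde B\cdot\tilde V$, we can write
$$\tilde V=\sigma\Lambda+s\,\beta(\Lambda)\times\nabla_y\Phi+\mathcal R, \tag{4.9}$$
where
$$\mathcal R=\sigma b+\frac{\mathcal E}{\langle\tilde B\rangle^2}+s\big(\beta(\tilde B)-\beta(\Lambda)\big)\times\mathcal E+s\,\beta(\Lambda)\times(\mathcal E-\nabla_y\Phi).$$
By (4.3), (4.4) and (4.8),
$$|\sigma|+|\mathcal R|\le CL^{-1}(m^2|\tilde V|+\tilde\Gamma). \tag{4.10}$$

The second term of (4.9) contributes nothing to (4.7). Indeed,
$$sw\nabla_y\Phi=\pm\tfrac12\nabla_y(sw^2).$$
This remains true when $s$ jumps, because then $c=0$ and $w$ has zero trace on the interface. For fixed $t$ the vector $\beta(\Lambda)$ is constant, so $\beta(\Lambda)\times\nabla_y(sw^2)$ is divergence free in $y$.

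For the first term of (4.9), note that $w\sigma=h\circ X$ for an integrable function $h$ of $x$ alone. Changing variables,
$$\int w\sigma\,(\partial_t-\Lambda\cdot\nabla_y)\eta^2\,dy\,dt=\rho^{-3}\int h(x)\int\frac{d}{dt}\Big[\eta^2\Big(\frac{x-\gamma(t)}\rho,t\Big)\Big]dt\,dx=0 .$$

These two cancellations give
$$\int w\,\tilde V\cdot\nabla_y\eta^2=\int w\,\big(\sigma\,\partial_t\eta^2+\mathcal R\cdot\nabla_y\eta^2\big).$$
Insert this into (4.7), and use (4.10) and Young's inequality:
$$\int_{\{w>0\}}\eta^2|\tilde V|^2\le\frac C{L^2}\int m^4w^2|\nabla_{y,t}\eta|^2+C\int_{\{w>0\}}\eta^2\tilde\Gamma^2 .$$
With (4.5), this yields
$$\int\eta^2m^{-2}|\nabla_{y,t}w|^2\le C\int m^4w^2|\nabla_{y,t}\eta|^2+CL^2\int_{\{w>0\}}\eta^2\tilde\Gamma^2. \tag{4.11}$$
By Hölder's inequality and the $L^q$ bounds on $m$, the left side is at least $C^{-1}\|\eta\nabla_{y,t}w\|_{p_1}^2$.

**Step 4: conclusion.** On $Q_1$ define
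$$\mu=(m^4+\rho^{-2\alpha}\tilde\Gamma^2)\,dy\,dt.$$
This measure gives mass at most $Cr^{\lambda+1}$ to balls of radius $r$. For the term $m^4$, use Hölder's inequality and $\lambda+1<4$. For the other term, use that on each slice $t=\text{const}$ the integral of $\tilde\Gamma^2$ over a ball of radius $r$ is at most $C\rho^{\lambda-1}r^\lambda$.

Let $M_\pm=\sup_{Q_1}\pm(\Phi-c)$. By (4.6), $M_\pm\ge0$. For any $N_\pm>M_\pm$, inequalities (4.6) and (4.11) show that $U=\pm(\Phi-c)/N_\pm$ satisfies the measure condition of Lemma 10 and (4.1), with $\varepsilon=L\rho^\alpha/N_\pm$. The constant $K$ depends only on the data.

Let $\theta$ be given by Lemma 10, and take $N_\pm=M_\pm+\theta^{-1}L\rho^\alpha$, so that $\varepsilon\le\theta$. Then
$$\pm(\Phi-c)\le(1-\theta)N_\pm\quad\text{on }Q_{1/2}.$$
For almost every $|t|<1/2$ the same bounds hold for $\phi$ on $D_{\rho/2}(\gamma(t))$. Letting $t\to0$, they hold on $D_{\rho/2}(z)$. Add the two bounds and use $M_++M_-\le\operatorname{osc}_{D_{\hat\rho}(z)}\phi$. ∎

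## 5. Proof of Theorem 2

**Step 1: a Dini modulus for $\phi$.** We claim that
$$\omega(z,r):=\operatorname*{osc}_{D_r(z)}\phi\le C\ell(r)^{-2}\qquad(z\in D_{1/8},\ 0<r\le1). \tag{5.1}$$
By Proposition 9 we may assume that $r$ is small.

First let $z\in D_{1/2}$, with $z\in\partial G$ or $D_{\sqrt r}(z)\subset G$. Put $\Theta=2C_1\ell(r)$. For $r\le\varrho\le\sqrt r/\Theta$, Proposition 11 with $\rho=2\varrho$ gives
$$\omega(z,\varrho)\le(1-\theta)\,\omega(z,\Theta\varrho)+C\ell(r)r^{\alpha/2}.$$
We can iterate this $\lfloor\log(r^{-1/2})/\log\Theta\rfloor$ times. Therefore
$$\omega(z,r)\le C\exp\Big(-\frac{\ell(r)}{C\log\ell(r)}\Big)+C\ell(r)r^{\alpha/2}\le C\ell(r)^{-2}.$$

For any other $z\in G\cap D_{1/4}$, there is $z'\in\partial G\cap D_{1/2}$ with $D_r(z)\subset D_{2\sqrt r}(z')$. Since $\ell(2\sqrt r)\ge\ell(r)/C$, the same bound follows. For $z\in D_{1/8}\setminus G$, use $\omega(z,r)\le\omega(Rz,2r)$. This proves (5.1).

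**Step 2: $B$ is continuous.** Apply (2.7) with a cutoff between $D_r(z)$ and $D_{2r}(z)$, with $c$ the mean of $\phi$ on $D_{2r}(z)$, and with $k=\omega(z,2r)$. The last term of (2.7) vanishes. So for $z\in D_{1/8}$ and $r\le1/2$,
$$e_V(z,r)\le C\ell(r)^{-4}+Cr^{\lambda-1}\le C\ell(r)^{-4}.$$
Also $e_B(z,r)\le Cr$, because $B\in L^6$.

Now take $\zeta$ supported in $D_{1/10}$ and equal to $1$ on $D_{1/12}$, and put $Z=\zeta B$. Then $e_{h_\zeta}(x,r)\le C\ell(r)^{-4}$ for all $x$ and $r$. Since $\ell(r)\le(1+i)\ell(2^ir)$, Lemma 7 gives $e_{\nabla Z}(x,r)\le C\ell(r)^{-4}$. Hence the means of $Z$ satisfy
$$|Z_{r/2}-Z_r|+r|\nabla Z_r|\le C\ell(r)^{-2}.$$
The right side is summable over dyadic $r\le1$. So $Z$ is bounded by $C$ and has modulus of continuity $C/\ell(r)$.

**Step 3: the Hölder exponent.** By (2.5), we now have $\phi\in H^1(G\cap D_{1/12})$, with norm at most $C$. By (1.4), it solves
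$$\operatorname{div}\big(\mathcal A(B)(\nabla\phi+F)\big)=0\quad\text{in }G\cap D_{1/12}. \tag{5.2}$$
On $\partial G$ it satisfies $\phi=0$ in case (P), and $\mathcal A(B)(\nabla\phi+F)\cdot n=0$ in case (N). The coefficients are bounded and have a controlled modulus of continuity. They are uniformly elliptic, since $\mathcal A(B)\xi\cdot\xi\ge|\xi|^2/\langle B\rangle^2$.

We apply Campanato's estimate for divergence-form equations with continuous, not necessarily symmetric, coefficients [16, Ch. 3]. It states that divergence-form data in $M^{2,\lambda}$, $\lambda<3$, give a gradient in $M^{2,\lambda}$. It holds in the interior, and up to a $C^1$ boundary under Dirichlet or conormal conditions.

Thus $\nabla\phi$ and $V$ are bounded in $M^{2,\lambda}(G\cap D_{1/20})$. By reflection, $V$ is bounded in $M^{2,\lambda}(D_{1/40})$. Since $a>\lambda$ and $B$ is bounded, Lemma 7 gives $[\nabla(\zeta B)]_\lambda\le C$ for a cutoff $\zeta$ supported in $D_{1/40}$ and equal to $1$ on $D_{1/80}$. Morrey's Dirichlet growth theorem gives $\|\zeta B\|_{C^\alpha}\le C$. A finite covering completes the proof. ∎

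## 6. Smoothness and existence

### Proof of Theorem 1

The spaces below are local in the interior case, and taken up to $\partial\Omega$ in the boundary case. We use three classical linear results, valid for integers $k\ge0$.

- **Stokes system** [11, Ch. IV]. A force in $W^{k,q}$, $1<q<\infty$, gives a velocity in $W^{k+2,q}$.
- **Scalar Schauder theory** [16, Ch. 3]. Elliptic coefficients and divergence-form data in $C^{k,1/2}$ give a solution in $C^{k+1,1/2}$, under Dirichlet or conormal conditions.
- **Div–curl system** [13, Ch. 7]. If $B\in H^1$, $\operatorname{div}B=0$ and $\operatorname{curl}B\in C^{k,1/2}$, then $B\in C^{k+1,1/2}$. At the boundary one assumes $B\cdot n=0$ or $B\times n=0$.

Since $u\in L^6$, Theorem 2 with $\lambda=2$ gives $B\in C^{1/2}$. Hence $J\times B\in L^2$. As $(u\cdot\nabla)u\in L^{3/2}$, we get $u\in W^{2,3/2}\subset W^{1,3}$. Then $(u\cdot\nabla)u\in L^2$, and so $u\in H^2\subset W^{1,6}$.

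Suppose that $B\in C^{k,1/2}$ and $u\in W^{k+1,6}\subset C^{k,1/2}$. By (5.2), the local potentials $\phi$ belong to $C^{k+1,1/2}$. Therefore
$$J=u+\mathcal A(B)(\nabla\phi+g-u)\in C^{k,1/2},$$
and so $B\in C^{k+1,1/2}$. The force $f+J\times B-(u\cdot\nabla)u$ lies in $W^{k,6}$, so $u\in W^{k+2,6}$. By induction $u$ and $B$ are smooth, and (1.1) shows that $\pi$ is smooth. ∎

### Proof of Corollary 3

By Theorem 1 it suffices to construct a weak solution. We use the standard Galerkin method, as in [17].

Let $\Omega$ be bounded. Consider the divergence-free $H^1$ fields with $B\cdot n=0$ in case (P), or with $B\times n=0$ in case (N). The curl-free ones form a finite-dimensional space of smooth fields. Let $\mathcal X$ be its $L^2$-orthogonal complement among these fields. On $\mathcal X$ we have $\|B\|_{H^1}\le C\|\operatorname{curl}B\|_2$ [3].

Take a sequence $\psi_i$ that is $C^1$-dense in $C^\infty(\overline\Omega)$ in case (P), or in $C_c^\infty(\Omega)$ in case (N). From each $\psi_i$ subtract a gradient, found by solving a Neumann or a Dirichlet problem respectively, and then subtract the projection onto the curl-free fields. This gives smooth $\psi_i'\in\mathcal X$ with $\operatorname{curl}\psi_i'=\operatorname{curl}\psi_i$. Use the $\psi_i'$ as Galerkin functions for $B$, and a dense sequence of divergence-free test fields for $u$.

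Test (1.1) with $u$ and (1.2) with $B$. The nonlinear terms cancel, because
$$(J\times B)\cdot J=0,\qquad (J\times B)\cdot u+(u\times B)\cdot J=0.$$
What remains is the coercive expression
$$\nu\|\nabla u\|_2^2+\|J\|_2^2-\int f\cdot u-\int g\cdot J.$$
Brouwer's theorem therefore gives Galerkin solutions that are bounded in $H^1$. A subsequence converges weakly in $H^1$ and strongly in $L^4$. This suffices to pass to the limit in every term, and the limit is a weak solution.

On $\mathbb R^3$, use divergence-free test fields for both unknowns. The limit lies in $\dot H^1\cap L^6$ and solves (1.1). The distribution $\operatorname{curl}E$ is divergence free and annihilates divergence-free test fields, so it is harmonic. Since $E\in L^{3/2}+L^2+L^3$, the mean value property with radial mollifiers of radius tending to infinity gives $\operatorname{curl}E=0$. ∎

### Proof of Corollary 4

The profile must be divergence free and satisfy
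$$\mathcal N(\mathcal B):=-\tfrac12y\cdot\nabla\mathcal B+\operatorname{curl}\big(\operatorname{curl}\mathcal B+\operatorname{curl}\mathcal B\times\mathcal B\big)=0 .$$
We first construct a weak profile, using a cutoff device of Bradshaw and Tsai [4]. For divergence-free fields,
$$\operatorname{curl}(\mathcal B\times y)=2\mathcal B+y\cdot\nabla\mathcal B. \tag{6.1}$$
Let $\chi$ be smooth, equal to $0$ near the origin and to $1$ outside $D_1$. Put
$$W=\operatorname{curl}\big(\tfrac12\chi(y/\varrho)\,B_0\times y\big).$$
This field is smooth, bounded and divergence free. By (6.1) it equals $B_0$ for $|y|>\varrho$. By scaling, we can fix $\varrho$ so large that $\|\operatorname{curl}W\|_\infty\le1$. By homogeneity, $\mathcal N(W)=O(|y|^{-2})$, so $\mathcal N(W)\in L^2(\mathbb R^3)$.

For a divergence-free test field $b$,
$$\int\mathcal N(W+b)\cdot b=\tfrac34\|b\|_2^2+\|\operatorname{curl}b\|_2^2+\int(\operatorname{curl}W\times b)\cdot\operatorname{curl}b+\int\mathcal N(W)\cdot b .$$
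The right side is at least
$$\tfrac14\|b\|_2^2+\tfrac12\|\nabla b\|_2^2-\|\mathcal N(W)\|_2\|b\|_2.$$
The Galerkin method gives a divergence-free $b\in H^1(\mathbb R^3)$ such that $\mathcal N(W+b)$ annihilates divergence-free test fields. This distribution is also divergence free, hence harmonic. Its components are finite sums of terms $h$, $\partial_ih$ and $\partial_i(y_ih)$ with $h\in L^{3/2}+L^2$. The mean value argument above shows that it vanishes.

Let $\mathcal B=W+b$. On any ball write $\mathcal B=\operatorname{curl}\Psi$ with $\operatorname{div}\Psi=0$. By (6.1), $\mathcal B$ solves (1.2) there with
$$u=0,\qquad g=\tfrac12\mathcal B\times y-\Psi\in L^6_{\rm loc}.$$
Theorem 2 gives $\mathcal B\in C^{1/2}_{\rm loc}$. Whenever $\mathcal B\in C^{k,1/2}_{\rm loc}$, we also have $g\in C^{k,1/2}_{\rm loc}$. The induction in the proof of Theorem 1 therefore shows that $\mathcal B$ is smooth. Finally,
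$$\|\mathcal B(\cdot/\sqrt t)-B_0\|_2=t^{3/4}\|\mathcal B-B_0\|_2\le Ct^{3/4}.\qquad ∎$$
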